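\documentclass{amsart}
\usepackage{amsmath,amssymb}

\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{Prop}[theorem]{Proposition}
\newtheorem{Cor}[theorem]{Corollary}
\theoremstyle{remark}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}

\newcommand{\bbn}{\mathbb N}
\newcommand{\bbz}{\mathbb Z}
\newcommand{\bbq}{\mathbb Q}
\newcommand{\bbr}{\mathbb R}
\newcommand{\bbf}{\mathbb F}
\newcommand{\bba}{\mathbb A}
\newcommand{\mt}{\mathcal T}
\newcommand{\mup}{\mathcal U}
\newcommand{\mb}{\mathcal B}
\newcommand{\mc}{\mathcal C}
\newcommand{\wB}{\widetilde B}
\newcommand{\wQ}{\widetilde Q}
\newcommand{\eu}[1]{\langle #1\rangle}
\DeclareMathOperator{\Hom}{Hom}
\DeclareMathOperator{\Ext}{Ext}
\DeclareMathOperator{\End}{End}
\DeclareMathOperator{\Aut}{Aut}
\DeclareMathOperator{\Gr}{Gr}
\DeclareMathOperator{\Res}{Res}
\DeclareMathOperator{\ch}{ch}
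\DeclareMathOperator{\im}{im}
\DeclareMathOperator{\coker}{coker}

\begin{document}

\title[Positivity for acyclic quantum cluster algebras]{On positivity for acyclic quantum cluster algebras of skew-symmetrizable type}
\author{Claude}
\date{Autonomous unpublished manuscript}

\subjclass[2020]{Primary 13F60, 16G20; Secondary 17B37}
\keywords{Quantum cluster algebra, positivity, valued quiver, quiver Hecke algebra}

\begin{abstract}
In \cite{Dav}, Davison proved the positivity of quantum cluster variables for skew-symmetric exchange matrices. We prove it, in every seed and with arbitrary coefficients, for all skew-symmetrizable matrices which are mutation equivalent to an acyclic one. We also show that the quiver Grassmannians of rigid representations of acyclic valued quivers have counting polynomials with nonnegative coefficients. The proof combines the cluster multiplication formula with characters of quiver Hecke algebras.
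\end{abstract}

\maketitle

\section*{Introduction}

A cluster variable is a Laurent polynomial in any given cluster \cite{FZ}, and its coefficients are nonnegative \cite{LS,GHKK}. Berenstein and Zelevinsky \cite{BZ} defined quantum cluster algebras and showed that a quantum cluster variable $z$ has, in each seed $t$, an expansion
\[
z=\sum_a c_a(v)X_t^a,\qquad c_a(v)\in\bbz[v^{\pm1}].
\]
The quantum positivity conjecture asserts that $c_a(v)\in\bbn[v^{\pm1}]$.

For skew-symmetric matrices the conjecture is a theorem. It was proved by Qin \cite{Qin} for an acyclic seed $t$, by Kimura and Qin \cite{KQ} for every seed of an algebra having an acyclic seed, and by Davison \cite{Dav} in general. Another proof, through theta functions, is given in \cite{DM}.

Much less is known for skew-symmetrizable matrices. Positivity holds in rank two \cite{Ru1} and for algebras coming from orbifolds (see \cite{Huang}). In \cite{KKOP}, the classes of simple modules over symmetrizable quiver Hecke algebras are shown to be positive in the seeds of quantum unipotent groups attached to reduced words. For an acyclic initial seed, Rupel \cite{Ru2} expressed the other cluster variables as
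\begin{equation}\label{intro}
X_M=\sum_e v^{-\eu{e,M-e}}\,|\Gr_e(M)|\,X^{\gamma(M)+\wB e},\qquad v=\sqrt q,
\end{equation}
where $M$ is an exceptional representation of a valued quiver over $\bbf_q$. He deduced that $|\Gr_e(M)|$ is a polynomial in $q$, and left its positivity open.

Purity of cohomology does not settle this question, because Frobenius may act on algebraic cycles with negative trace. Such signs do occur for valued quivers. For the vertex fields $\bbf_{q^2},\bbf_{q^3}$ and the bimodule $\bbf_{q^6}$, the number of indecomposable representations of dimension vector $(1,1)$ is
\[
\frac{(q^6-1)(q-1)}{(q^2-1)(q^3-1)}=q^2-q+1.
\]
Quantum greedy elements can also have negative coefficients \cite{LLRZ}.

The aim of this paper is to prove the quantum positivity conjecture for every skew-symmetrizable algebra having an acyclic seed (Theorem \ref{main}), and the positivity of Rupel's polynomials (Theorem \ref{grass}). The seed $t$ need not be acyclic. As far as we know, both statements were open already for wild valued quivers with three vertices.

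The proof has three parts. First, we show that the numbers of composition series of an exceptional module form the graded character of a simple module over a quiver Hecke algebra. This rests on the uniqueness of cuspidal modules \cite{KR,McN,TW}. We pass from characters to the quantum torus by Feigin's homomorphism, which was related to \eqref{intro} in \cite{BR,Ru3}.

Second, we show that the images of these simple modules include all cluster variables. Here we use the method of Xu \cite{Xu}, who derived the cluster multiplication theorem from the Auslander--Reiten formula and an identity which he called high order associativity. Over a finite field his method gives the exchange relations for any compatible pair. The formulas of this part are not new in substance (see \cite{Ru2,CDZ,FuZ}).

Third, we transport positivity from the acyclic seed to all the others. As in \cite{HL,KK,KKOP}, we multiply by a large cluster monomial and consider the composition factors. In \cite{KK,KKOP} these are controlled by $R$-matrices, which in the symmetrizable case require affinizations of the cluster modules. We replace them by an elementary estimate on the positive real locus.

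Section \ref{prelim} fixes notation and lists the results we quote. Sections \ref{flags} and \ref{mult} contain the first two parts of the proof. Section \ref{last} contains the third part, the main theorems and an example.

\section{Preliminaries}\label{prelim}

\subsection{Quantum cluster algebras}
We follow \cite{BZ}. Let $r\ge n$, let $Q_0=\{1,\dots,n\}$, and let $\epsilon_1,\dots,\epsilon_r$ be the standard basis of $\bbz^r$. The first $n$ coordinates are \emph{mutable}, and a vector is \emph{frozen} if they vanish. A \emph{compatible pair} consists of an integer $r\times n$ matrix $\wB=(b_{ij})$ with columns $b_j$ and a skew-symmetric integer form $\Lambda$ on $\bbz^r$ such that
\begin{equation}\label{compat}
\Lambda(b_j,\epsilon_i)=\delta_{ij}d_j,\qquad d_j>0 .
\end{equation}
Then $\wB$ is injective, and $d_ib_{ij}=\Lambda(b_i,b_j)=-d_jb_{ji}$ for $i,j\in Q_0$.

Put $\bba=\bbz[v^{\pm1}]$. Each seed $t$ carries a compatible pair $(\Lambda_t,\wB_t)$, always with the same $d_j$. It also carries a quantum torus $\mt_t$ with $\bba$-basis $X_t^a$, $a\in\bbz^r$, and product
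\[
X_t^aX_t^{a'}=v^{\Lambda_t(a,a')}X_t^{a+a'}.
\]
All these tori have the same skew field of fractions. The cluster variables of $t$ are $x_{i;t}=X_t^{\epsilon_i}$, $i\in Q_0$. Mutation at $k$ replaces $x_{k;t}$ by
\[
X_t^{-\epsilon_k+[b_{k;t}]_+}+X_t^{-\epsilon_k+[-b_{k;t}]_+}.
\]
By the Laurent phenomenon \cite[\S5]{BZ}, every cluster variable lies in $\mup=\bigcap_t\mt_t$.

An element of $\mt_t$ is \emph{positive in $t$} if its coefficients lie in $\bbn[v^{\pm1}]$. It is \emph{homogeneous in $t$} if its exponents lie in one coset of $\wB_t\bbz^n$. We write $u\doteq u'$ if $u=v^cX_t^fu'$ for an integer $c$ and a frozen vector $f$; this does not depend on $t$. By \eqref{compat}, $X_t^f$ commutes with any homogeneous element up to a power of $v$.

Let $t'$ be the mutation of $t$ at $k$, and put $x=x_{k;t}$, $x'=x_{k;t'}$. Let $\mt^\circ$ be the span of the $X_t^a$ with $a_k=0$. For $j\ge0$, the element $\Pi_j=(x')^jx^j$ is a product of $j$ binomials in $\mt^\circ$ whose coefficients are powers of $v$. The same holds for $x^j(x')^j$.

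\begin{lemma}\label{adjacent}
\begin{enumerate}
\item An element $\sum_jP_jx^j$ with $P_j\in\mt^\circ$ lies in $\mt_{t'}$ if and only if $P_{-j}\in\mt^\circ\Pi_j$ for all $j>0$.
\item For any seed $t$ we have $\mt_t\cap\bbq(v)\,\mup=\mup$.
\item An element of $\mup$ which is homogeneous in one seed is homogeneous in all seeds.
\end{enumerate}
\end{lemma}

\begin{proof}
For $j\ge0$ we have $x^j=x^j(x')^j\cdot(x')^{-j}$ and $x^{-j}=\Pi_j^{-1}(x')^j$. This gives (1).

The leading coefficient of $\Pi_j$, for any additive total order on $\bbz^r$, is a power of $v$. Hence, if $P\in\bbq(v)\mt^\circ$ and $P\Pi_j\in\mt^\circ$, long division shows $P\in\mt^\circ$. So (2) follows by induction along a sequence of mutations.

For (3), let $E$ be the automorphism of $\bbz^r$ which sends $\epsilon_k$ to $-\epsilon_k+[-b_{k;t}]_+$ and fixes the other $\epsilon_i$. The rule for matrix mutation gives $E\wB_{t'}\bbz^n=\wB_t\bbz^n$. If $a_k\ge0$, then $X_{t'}^a$ is homogeneous in $t$, with exponents in $Ea+\wB_t\bbz^n$. If $u\in\mup$ is homogeneous in $t$, apply this to the monomials of $u(x')^j$ for large $j$.
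\end{proof}

These constructions and Lemma \ref{adjacent}(1) remain valid when $v$ is a positive real number and $\bba$ is replaced by $\bbr$. The expansions of an element of $\mup$ in different seeds specialize compatibly, since after clearing denominators they are related by identities in one torus. For $v=1$ we recover the clusters of \cite{FZ}. The exchange relations are subtraction free, so any two of these clusters are related by a bijection of $\bbr_{>0}^r$.

\subsection{Hereditary algebras and the cluster category}\label{hered}
From now on we fix an acyclic seed $t_0$, numbered so that $b_{ij}\ge0$ for $i<j\le n$. We omit $t_0$ from the notation. Let $\wQ_0$ be the ordered set
\[
1'<\dots<n'<1<\dots<n,
\]
and put $d_{i'}=d_i$. The primed vertices will account for the initial cluster variables. Define a bilinear form on $\bbz^{\wQ_0}=\bigoplus\bbz\alpha_i$ by
\[
\eu{\alpha_i,\alpha_i}=d_i\quad(i\in\wQ_0),\qquad
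\eu{\alpha_i,\alpha_j}=d_ib_{ij},\quad
\eu{\alpha_i,\alpha_{i'}}=-d_i\quad(i,j\in Q_0,\ i>j),
\]
where the last formula holds for every $i\in Q_0$ and all other values are zero. Then $(\beta,\beta')=\eu{\beta,\beta'}+\eu{\beta',\beta}$ is a symmetrizable Cartan datum. For $\beta\in\bbz^{\wQ_0}$ and $e\in\bbz^{Q_0}$ put
\[
\gamma(\beta)=-\sum_{i\in Q_0}d_i^{-1}\eu{\alpha_i,\beta}\,\epsilon_i,\qquad p(\beta,e)=\gamma(\beta)+\wB e .
\]
By \eqref{compat}, $\Lambda(\wB e,\gamma(\beta))=-\eu{e,\beta}$ and $\Lambda(\wB e,\wB e')=\eu{e,e'}-\eu{e',e}$. Hence
\begin{equation}\label{form}
\Lambda\big(p(\beta,e),p(\beta',e')\big)=\Lambda\big(\gamma(\beta),\gamma(\beta')\big)+\eu{e',\beta-e}-\eu{e,\beta'-e'} .
\end{equation}
Moreover, for $i\in Q_0$,
\begin{equation}\label{coindex}
p(e,e)_i=-d_i^{-1}\eu{e,\alpha_i}.
\end{equation}

Let $q$ be a prime power. Let $H$ be a finite-dimensional hereditary $\bbf_q$-algebra with simple modules $S_i$, $i\in Q_0$, whose Euler form $\dim\Hom-\dim\Ext^1$ is $\eu{-,-}$. Such an algebra exists for every $q$: take the tensor algebra of a species with vertex fields $\bbf_{q^{d_i}}$. Dimensions are taken over $\bbf_q$. \emph{Whenever $H$-modules are involved, we set $v=\sqrt q$.}

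Inside $\eu{-,-}$, $\gamma$ and $p$, a module stands for its class in $\bbz^{Q_0}$. We denote by $\Gr_e(M)$ the set of submodules of class $e$, and by $P_i$, $I_i$ the projective cover and injective hull of $S_i$. A module $M$ is \emph{rigid} if $\Ext^1(M,M)=0$, and \emph{exceptional} if it is also indecomposable. In the latter case $\End M$ is a field. In agreement with \eqref{intro}, put
\[
\omega_M(U)=v^{-\eu{U,M/U}}X^{p(M,U)},\qquad X_M=\sum_{U\subseteq M}\omega_M(U).
\]
The functor $\tau=D\Ext^1(-,H)$ is left exact, it has the left adjoint $\tau^-$, and the Auslander--Reiten formula reads $\Ext^1(M,N)\cong D\Hom(N,\tau M)$.

Let $\mc$ be the cluster category of $H$ \cite{BMRRT}. The projection from the derived category is a triangle functor \cite{Kel}, and $\tau\cong[1]$ in $\mc$. The indecomposable objects are the indecomposable modules and the objects $P_i[1]\cong I_i[-1]$. We put $X_{P_i[1]}=x_i$. For modules $M,N$ we have
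\[
\Ext^1_\mc(M,N)\cong\Ext^1(M,N)\oplus D\Ext^1(N,M),\qquad \Ext^1_\mc(P_i[1],M)\cong\Hom(P_i,M).
\]
For indecomposable $Y$ let $d(Y)=\dim(\End_\mc Y/\mathrm{rad})$. Thus $d(M)=\dim\End M$ for an exceptional module, and $d(P_i[1])=d_i$. We use the following facts from \cite[\S\S5--7]{BMRRT}.

\begin{itemize}
\item[(C)] Let $T$ be a basic cluster-tilting object and $Y$ an indecomposable summand. There is a unique indecomposable $Y^*\not\cong Y$ such that $(T/Y)\oplus Y^*$ is cluster-tilting. One has $\dim\Ext^1_\mc(Y,Y^*)=d(Y)=d(Y^*)$. The middle terms of the nonsplit triangles $Y^*\to E\to Y\to$ and $Y\to E'\to Y^*\to$ lie in $\mathrm{add}(T/Y)$.
\end{itemize}

\subsection{Quiver Hecke algebras}
The \emph{weight} of a word $\nu=\nu_1\cdots\nu_\ell$ in the alphabet $\wQ_0$ is $\sum_s\alpha_{\nu_s}$. We identify a word with its characteristic function. The shuffle product of functions on words is
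\[
(\varphi*\varphi')(\nu)=\sum_{J\subseteq\{1,\dots,\ell\}}v^{c(J)}\varphi(\nu_J)\varphi'(\nu_{J^c}),\qquad
c(J)=\sum_{s\in J,\ s'\notin J,\ s>s'}(\alpha_{\nu_s},\alpha_{\nu_{s'}}),
\]
where $\nu_J$ is the subword in the positions $J$. Let $[a]_i!$ be the balanced quantum factorial in $v^{d_i}$. For $\beta=\sum\beta_i\alpha_i$ with $\beta_i\ge0$, put $[\beta]!=\prod[\beta_i]_i!$, and let $w(\beta)$ be the weakly increasing word of weight $\beta$.

Let $R(\beta)$ be the quiver Hecke algebra over $\mathbb C$ of our Cartan datum \cite{KL1,KL2,Rou}. It is a graded algebra with orthogonal idempotents $1_\nu$ indexed by the words of weight $\beta$. Its modules will be graded and finite-dimensional, with characters
\[
\ch V(\nu)=\sum_j\dim(1_\nu V)_j\,v^{-j}.
\]
We need the following results of \cite[\S\S2--3]{KL1} and \cite{KL2}.

\begin{itemize}
\item[(K1)] Every simple module has a unique shift whose character is invariant under $v\mapsto v^{-1}$. We call this shift \emph{normalized}.
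\item[(K2)] Taking the sum of the $1_\nu V$ over the words having a prefix of weight $\eta$ is an exact functor $\Res_\eta$ to $R(\eta)\otimes R(\beta-\eta)$-modules. It has a left adjoint, which sends $V'\boxtimes V''$ to a module $V'\circ V''$ with character $\ch V'*\ch V''$.
\item[(K3)] We have $\ch V(i_1^{a_1}\cdots i_m^{a_m})\in\prod_s[a_s]_{i_s}!\cdot\bbn[v^{\pm1}]$. The algebra $1_{w(\beta)}R(\beta)1_{w(\beta)}$ is a tensor product of nil-Hecke algebras. Up to shift it has one simple module, of graded dimension $[\beta]!$.
\item[(K4)] The characters of the normalized simple modules form a basis of the $\bba$-dual of Lusztig's integral form $\mathbf f_\bba$.
\end{itemize}

By (K3), there is exactly one normalized simple module $V(\beta)$ whose character does not vanish at $w(\beta)$, and its value there is $[\beta]!$.

We use (K4) through three consequences. The characters of the normalized simple modules remain linearly independent when $v$ is specialized to a positive real number. Over $\bbq(v)$ they span the same space as the shuffle products of letters. At $v=1$ they are linear forms on $U(\mathfrak n)$, where $\mathfrak n$ is the positive part of the Kac--Moody algebra and a word stands for a product of Chevalley generators.

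\section{Flags of exceptional modules}\label{flags}

\subsection{Feigin's homomorphism}
For a function $\varphi$ on words of weight $\beta$, and $0\le e\le\beta$ with $e\in\bbn^{Q_0}$, put
\[
c_e(\varphi)=\frac{\varphi\big(w(e)\,w(\beta-e)\big)}{[e]!\,[\beta-e]!},\qquad
\Psi(\varphi)=\sum_ec_e(\varphi)X^{p(\beta,e)}.
\]

\begin{Prop}\label{feigin}
If $\varphi,\varphi'$ have weights $\beta,\beta'$, then
\[
\Psi(\varphi)\Psi(\varphi')=v^{\Lambda(\gamma(\beta),\gamma(\beta'))-\eu{\beta,\beta'}}\,\Psi(\varphi*\varphi').
\]
\end{Prop}

\begin{proof}
Since $\eu{\alpha_i,\alpha_j}=0$ for $i<j$, the shuffles of $w(e)$ and $w(e')$ which produce $w(e+e')$ contribute in total
\[
v^{\eu{e,e'}}\frac{[e+e']!}{[e]!\,[e']!}.
\]
Apply this to both halves of the word $w(f)w(\beta+\beta'-f)$. Pairs of letters in different halves contribute $v^{(\beta-e,e')}$. We obtain
\[
c_f(\varphi*\varphi')=\sum_{e+e'=f}v^{\eu{e,e'}+\eu{\beta-e,\beta'-e'}+(\beta-e,e')}\,c_e(\varphi)c_{e'}(\varphi').
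\]
The exponent equals $\eu{\beta,\beta'}+\eu{e',\beta-e}-\eu{e,\beta'-e'}$. Now use \eqref{form}.
\end{proof}

For words with one letter, the definitions give
\begin{equation}\label{letters}
\Psi(i')=x_i,\qquad \Psi(i)=X^{\gamma(\alpha_i)}+X^{\gamma(\alpha_i)+b_i}\doteq x_i'\qquad(i\in Q_0),
\end{equation}
where $x_i'$ is obtained from $x_i$ by mutating $t_0$ at $i$. The \emph{bar involution} is the anti-automorphism of $\mt$ which inverts $v$ and fixes every $X^a$.

\begin{Cor}\label{family}
Let $\mb$ be the set of nonzero elements $\Psi(\ch V)$ with $V$ a normalized simple module. Then $\mb\subset\mup$, and:
\begin{itemize}
\item[(B1)] every element of $\mb$ is bar-invariant, homogeneous, and positive in $t_0$;
\item[(B2)] every product of two elements of $\mb$ is an $\bbn[v^{\pm1}]$-linear combination of elements of $\mb$.
\end{itemize}
\end{Cor}

\begin{proof}
Property (B1) follows from (K1) and (K3). For (B2), use Proposition \ref{feigin} and a composition series of $V\circ V'$. By (K4), \eqref{letters} and the Laurent phenomenon, $\mb\subset\bbq(v)\,\mup$. Lemma \ref{adjacent}(2) then gives $\mb\subset\mup$.
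\end{proof}

\subsection{Flag characters}
For $\varepsilon\in\Ext^1(M,N)$ let $0\to N\to L_\varepsilon\xrightarrow{\pi}M\to0$ be a corresponding sequence. The next lemma is the counting form of the fibre computation in \cite{Xu}.

\begin{lemma}\label{fibre}
Fix $U\subseteq M$ and $W\subseteq N$. Let $n_\varepsilon$ be the number of submodules $L'\subseteq L_\varepsilon$ with $L'\cap N=W$ and $\pi(L')=U$. Then
\[
n_0=|\Hom(U,N/W)|,\qquad \sum_\varepsilon n_\varepsilon=|\Ext^1(M,N)|\,q^{\eu{U,N/W}}.
\]
\end{lemma}

\begin{proof}
These submodules correspond to the splittings of
\[
0\to N/W\to\pi^{-1}(U)/W\to U\to0 .
\]
So $n_\varepsilon=|\Hom(U,N/W)|$ if $\varepsilon$ lies in the kernel of $\Ext^1(M,N)\to\Ext^1(U,N/W)$, and $n_\varepsilon=0$ otherwise. This map is surjective because $H$ is hereditary.
\end{proof}

Let $F_M(\nu)$ be the number of chains $0=M_0\subset\dots\subset M_\ell=M$ with $M_s/M_{s-1}\cong S_{\nu_s}$. The \emph{flag character} of $M$ is
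\[
\delta_M(\nu)=v^{-\kappa(\nu)}F_M(\nu),\qquad\kappa(\nu)=\sum_{s<s'}\eu{\alpha_{\nu_s},\alpha_{\nu_{s'}}}.
\]
A module of class $e$ has a unique filtration with successive quotients $S_1^{e_1},\dots,S_n^{e_n}$. So it has $v^{\kappa(w(e))}[e]!$ chains of type $w(e)$. It follows that
\begin{equation}\label{flagGr}
c_e(\delta_M)=v^{-\eu{e,M-e}}|\Gr_e(M)|,\qquad\Psi(\delta_M)=X_M .
\end{equation}

The following lemma is also a consequence of Green's theorem \cite{Green}.

\begin{lemma}\label{span}
For every $H$-module $M$, the function $\delta_M$ is a real linear combination of shuffle products of letters. In particular $X_M$ is a Laurent polynomial in every seed.
\end{lemma}

\begin{proof}
Let $\varepsilon\in\Ext^1(S_j,N)$. A composition series of $L_\varepsilon$ amounts to a composition series $N_\bullet$ of $N$, an index $s$, and a submodule $L'$ with $L'\cap N=N_s$ and $\pi(L')=S_j$. Its type is obtained by inserting $j$ after the $s$-th letter of the type of $N_\bullet$. This insertion increases $\kappa$ by $\eu{N_s,\alpha_j}+\eu{\alpha_j,N/N_s}$. By Lemma \ref{fibre}, the average number of $L'$ is $q^{\eu{\alpha_j,N/N_s}}$. Hence
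\[
|\Ext^1(S_j,N)|^{-1}\sum_\varepsilon\delta_{L_\varepsilon}=v^{-\eu{N,\alpha_j}}\,\delta_N*j .
\]
Put $G_\nu=\sum_L|\Aut L|^{-1}F_L(\nu)\,\delta_L$, the sum being over isomorphism classes. By Riedtmann's formula \cite{Rie}, the number of submodules of $L$ isomorphic to $N$ with quotient $S_j$ is
\[
\frac{|\{\varepsilon\mid L_\varepsilon\cong L\}|\cdot|\Aut L|}{|\Hom(S_j,N)|\,|\Aut S_j|\,|\Aut N|}.
\]
Since $|\Ext^1(S_j,N)|/|\Hom(S_j,N)|$ depends only on the class of $N$, we find that $G_{\nu j}$ is a positive multiple of $G_\nu*j$. So $G_\nu$ is a positive multiple of $\nu_1*\dots*\nu_\ell$.

Let $h$ be a real function on the words of a fixed weight, orthogonal to all $G_\nu$ for the standard scalar product. Then
\[
0=\sum_\nu v^{-\kappa(\nu)}h(\nu)\,(G_\nu\cdot h)=\sum_L|\Aut L|^{-1}(\delta_L\cdot h)^2 .
\]
Thus $h$ is orthogonal to every $\delta_L$, which proves the first assertion. The second follows from \eqref{flagGr}, Proposition \ref{feigin} and \eqref{letters}.
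\end{proof}

\begin{theorem}\label{cusp}
Let $M$ be an exceptional $H$-module of class $\beta$. Then $\delta_M$ is the specialization of $\ch V(\beta)$ at $v=\sqrt q$.
\end{theorem}

\begin{proof}
We begin with Schofield's stability condition \cite{Sch}. Let $0\ne U\subsetneq M$. Then $\Ext^1(U,M)=0$ and $\Hom(M,U)=0$, so $\eu{M,U}-\eu{U,M}<0$. By a small perturbation we obtain a linear form $\theta\colon\bbr^{Q_0}\to\bbr$ which is negative on all these $U$, and whose kernel meets $\bbq^{Q_0}$ exactly in $\bbq\beta$.

Call a function on words of weight $\beta$ \emph{semistable} if $\theta\le0$ on the weight of every prefix of every word in its support. Call an $R(\beta)$-module semistable if its character is. The function $\delta_M$ is semistable. By Lemma \ref{span} and (K2),
\begin{equation}\label{expand}
\delta_M=\sum_{V\in\mathcal S}c_V\ch V\qquad(v=\sqrt q),
\end{equation}
where $\mathcal S$ is a set of normalized simple modules and all $c_V$ are nonzero. The next two steps are the standard arguments for cuspidal modules; compare \cite[\S2]{TW}.

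\emph{Step 1. Every $V\in\mathcal S$ is semistable.} Consider the weights of the prefixes of the words in the supports of the $\ch V$, $V\in\mathcal S$. Among them choose $\eta$ with $\theta(\eta)$ maximal and, subject to this, of maximal height. Suppose that $\theta(\eta)>0$.

Let $V\in\mathcal S$ with $\Res_\eta V\ne0$, and let $V'\boxtimes V''$ be a simple submodule of $\Res_\eta V$. By adjunction, $V$ is a quotient of $V'\circ V''$. By the choice of $\eta$, we have $\theta\ge0$ on every suffix of a word of $V'$, and $\theta<0$ on every nonempty prefix of a word of $V''$. So no such suffix and prefix have the same weight. It follows that a shuffle of a word of $V'$ with a word of $V''$ has a prefix of weight $\eta$ only if it is their concatenation.

By (K2), $\Res_\eta(V'\circ V'')$ therefore has the character of $V'\boxtimes V''$, and is simple. Hence $\Res_\eta V=V'\boxtimes V''$, and $V$ is the only composition factor of $V'\circ V''$ on which $\Res_\eta$ does not vanish. Thus the nonzero modules $\Res_\eta V$, $V\in\mathcal S$, are simple and pairwise nonisomorphic up to shift. Their characters are linearly independent at $v=\sqrt q$. But $\delta_M$ vanishes on all words with a prefix of weight $\eta$. This contradicts \eqref{expand}.

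\emph{Step 2. There is at most one semistable normalized simple module.} Let $\mathfrak n$ be associated with the vertices in $Q_0$. Write $\mathfrak n=\mathfrak n_>\oplus\mathfrak n_0\oplus\mathfrak n_<$ according to the sign of $\theta$ on the roots. The roots of $\mathfrak n_0$ are proportional to $\beta$, and $(\beta,\beta)=2\dim\End M>0$. So they are real roots, and $\dim\mathfrak n_0\le1$ by \cite[Propositions 5.1 and 5.2]{Kac}.

At $v=1$, a semistable character vanishes on $U(\mathfrak n)_\eta U(\mathfrak n)_{\beta-\eta}$ whenever $\theta(\eta)>0$. We have $U(\mathfrak n)=U(\mathfrak n_>)U(\mathfrak n_0)U(\mathfrak n_<)$ and $\theta(\beta)=0$. So such a character is determined by its restriction to $U(\mathfrak n_0)_\beta$, which has dimension at most one. The claim follows from linear independence at $v=1$.

The two steps give $\delta_M=c\,\ch V$ for one $V$. Since $\delta_M(w(\beta))=[\beta]!$, we have $V=V(\beta)$ and $c=1$.
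\end{proof}

\section{The multiplication formula}\label{mult}

\subsection{High order associativity}
For $g\in\Hom(N,\tau M)$, let $M_g\subseteq M$ be the image of the adjoint morphism $\tau^-N\to M$. Then $g$ factors through $\tau U\subseteq\tau M$ if and only if $U\supseteq M_g$. So we have a bijection
\begin{equation}\label{hoa}
\{(W,U,g')\mid g'\in\Hom(N/W,\tau U)\}\longleftrightarrow\{(g,W,U)\mid W\subseteq\ker g,\ U\supseteq M_g\},
\end{equation}
where $W\subseteq N$ and $U\subseteq M$. This is the high order associativity of \cite[\S3]{Xu}. Put
\[
Z_g=\Big(\sum_{W\subseteq\ker g}\omega_N(W)\Big)\Big(\sum_{U\supseteq M_g}\omega_M(U)\Big).
\]
Note that $Z_0=X_NX_M$.

\begin{Prop}\label{product}
Let $M,N$ be $H$-modules and $\lambda=\Lambda(\gamma(N),\gamma(M))$. Then
\begin{align}
|\Ext^1(M,N)|\,X_NX_M&=v^\lambda\sum_{\varepsilon\in\Ext^1(M,N)}X_{L_\varepsilon},\label{m1}\\
v^\lambda X_{M\oplus N}&=\sum_{g\in\Hom(N,\tau M)}Z_g.\label{m2}
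\end{align}
Consequently
\begin{equation}\label{m3}
\big(|\Ext^1(M,N)|-1\big)X_NX_M=v^\lambda\sum_{\varepsilon\ne0}X_{L_\varepsilon}+\sum_{g\ne0}Z_g .
\end{equation}
\end{Prop}

\begin{proof}
Let $L'\subseteq L_\varepsilon$ satisfy $L'\cap N=W$ and $\pi(L')=U$. By \eqref{form},
\begin{equation}\label{term}
\omega_N(W)\,\omega_M(U)=v^\lambda q^{\eu{U,N/W}}\,\omega_{L_\varepsilon}(L').
\end{equation}
Together with Lemma \ref{fibre}, this gives \eqref{m1}. For $\varepsilon=0$, the Auslander--Reiten formula gives
\[
n_0=q^{\eu{U,N/W}}\,|\Hom(N/W,\tau U)|.
\]
Hence $v^\lambda X_{M\oplus N}=\sum_{W,U}|\Hom(N/W,\tau U)|\,\omega_N(W)\omega_M(U)$, and \eqref{hoa} turns this into \eqref{m2}. Substituting \eqref{m2} for the term $\varepsilon=0$ of \eqref{m1} gives \eqref{m3}.
\end{proof}

By \eqref{m1}, for a rigid module $M$ the element $X_M$ is a power of $v$ times the product of the $X_Y$ over its indecomposable summands $Y$. Applying \eqref{term} to $0\to K\to M\to M/K\to0$, we also get
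\begin{equation}\label{trunc}
\sum_{U\subseteq K}\omega_M(U)\doteq X_K\,X^{\gamma(M/K)},\qquad
\sum_{U\supseteq K}\omega_M(U)\doteq X^{p(K,K)}\,X_{M/K}.
\end{equation}

\subsection{Exchange relations}

\begin{Prop}\label{exchange}
Let $Y,Y^*,E,E'$ be as in \textup{(C)}, and put $d=d(Y)$. Then $E$ and $E'$ have no common indecomposable summand, and
\[
X_{Y^*}X_Y=Z_1+Z_2,\qquad X_YX_{Y^*}=v^\mu\big(Z_1+q^{\pm d}Z_2\big)
\]
for some integer $\mu$ and some sign. Up to $\doteq$, the elements $Z_1,Z_2$ are products of the $X_{Y'}$, where $Y'$ runs through the indecomposable summands of $E$ for one of them and of $E'$ for the other.
\end{Prop}

\begin{proof}
The statement is symmetric in $Y$ and $Y^*$, and at least one of them is a module.

\emph{Case 1. Both are modules.} By (C) we can name them $M,N$ so that $\Ext^1(N,M)=0$ and $\Ext^1(M,N)$ is one-dimensional over both $\End M$ and $\End N$. Then all nonzero $\varepsilon$ have the same middle term $L$. Any two nonzero $g\in\Hom(N,\tau M)$ differ by an automorphism of $M$, and also by one of $N$. So they have the same kernel $K$, the same $M_g$, and the same $Z_g=Z$. Now \eqref{m3} gives
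\[
X_NX_M=v^\lambda X_L+Z .
\]
By \eqref{m1} with $M,N$ interchanged, and then \eqref{m2},
\[
v^{2\lambda}X_MX_N=v^\lambda X_{M\oplus N}=v^\lambda X_L+q^dZ .
\]

It remains to identify $Z$. The module $M_g$ is a quotient of $\tau^-N$, so $\Hom(M_g,H)=0$. Hence
\[
0\to\tau M_g\to\tau M\to\tau(M/M_g)\to0
\]
is exact. Put $I=\tau M_g/\im g$. The functor $\tau^-$ is right exact and $\tau^-N\to\tau^-\tau M_g=M_g$ is surjective, so $\tau^-I=0$. Thus $I=\bigoplus I_j^{a_j}$ is injective, and $\coker g\cong I\oplus\tau(M/M_g)$. Since $M$ is indecomposable and not projective, $M/M_g$ has no projective summand. So the triangle of $g\colon N\to\tau M\cong M[1]$ has middle term
\[
K\oplus I[-1]\oplus M/M_g .
\]
By \eqref{coindex} and $\eu{M_g,\alpha_j}=-\eu{\alpha_j,\tau M_g}$, the $j$-th mutable coordinate of the vector $\gamma(N/K)+p(M_g,M_g)$ is $d_j^{-1}\eu{\alpha_j,I}=a_j$. So \eqref{trunc} gives
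\[
Z\doteq X_K\Big(\prod_jx_j^{a_j}\Big)X_{M/M_g},
\]
as required.

Let $Y'$ be an indecomposable summand of $L$. The components $N\to Y'$ and $Y'\to M$ are nonzero, since the sequence does not split. If $Y'$ were a summand of $K\subsetneq N$, we would obtain a nonzero noninvertible endomorphism of $N$. If it were a summand of the proper quotient $M/M_g$, we would obtain one of $M$. So the middle terms have no common summand.

\emph{Case 2. The two objects are a module $M$ and $P_i[1]$.} By (C), $d=d_i$ and $S_i$ occurs exactly once in $M$. Choose nonzero morphisms $P_i\to M$ and $M\to I_i$. Let $J$ and $P=\bigoplus P_j^{a_j}$ be the image and kernel of the first. Let $K$ and $I=\bigoplus I_j^{a'_j}$ be the kernel and cokernel of the second. The two middle terms are $M/J\oplus P[1]$ and $K\oplus I[-1]$.

A submodule of $M$ contains $J$ if it has $S_i$ as a composition factor, and lies in $K$ otherwise. Put
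\[
Z_1=\sum_{U\subseteq K}\omega_M(U)\,x_i,\qquad Z_2=\sum_{U\supseteq J}\omega_M(U)\,x_i .
\]
Then $X_Mx_i=Z_1+Z_2$. Since $\Lambda(\wB e,\epsilon_i)=d_ie_i$, we have $x_iX_M=v^\mu(Z_1+q^{-d}Z_2)$ for some $\mu$. The mutable parts of $\gamma(M/K)$ and $p(J,J)$ are $-\epsilon_i+\sum a_j'\epsilon_j$ and $-\epsilon_i+\sum a_j\epsilon_j$. Hence \eqref{trunc} gives
\[
Z_1\doteq X_K\prod_jx_j^{a_j'},\qquad Z_2\doteq\Big(\prod_jx_j^{a_j}\Big)X_{M/J}.
\]
A common summand of $M/J$ and $K$ would give a nonzero noninvertible endomorphism of $M$. Finally, $a_j\ne0$ forces $j<i$, while $a_j'\ne0$ forces $j>i$.
\end{proof}

We deduce Rupel's formula \cite{Ru2} for an arbitrary compatible pair.

\begin{Prop}\label{CC}
Let $v=\sqrt q$. For every seed $t$ there is a basic cluster-tilting object $\bigoplus_{i\in Q_0}T_i$ such that $x_{i;t}\doteq X_{T_i}$ and $d(T_i)=d_i$ for all $i$.
\end{Prop}

\begin{proof}
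For $t_0$ take $T_i=P_i[1]$. Assume the assertion for $t$, and let $t'$ be its mutation at $k$. Put $Y=T_k$. By (C), $d(Y^*)=d_k$, so we must show that $X_{Y^*}\doteq x_{k;t'}$.

In Proposition \ref{exchange}, each $Z_s$ is a power of $v$ times a monomial $X_t^{a_s}\in\mt^\circ$. The mutable parts of $a_1,a_2$ are nonnegative and have disjoint supports. By Lemma \ref{span}, $X_{Y^*}=(Z_1+Z_2)X_Y^{-1}$ lies in $\mt_{t'}$. So Lemma \ref{adjacent}(1) gives $P\in\mt^\circ$ with
\[
Z_1+Z_2=P\,\Pi_1,\qquad X_{Y^*}\doteq P\,x_{k;t'} .
\]
Newton polytopes add under multiplication, and the exponents of $\Pi_1$ are $[\pm b_{k;t}]_+$. Therefore $a_1-a_2=j\,b_{k;t}$ for a real number $j$ with $|j|\ge1$.

On the other hand,
\[
X_Y(Z_1+Z_2)=v^\mu\big(Z_1+q^{\pm d_k}Z_2\big)X_Y .
\]
By \eqref{compat}, this means $|j|\,d_k=d_k$. So $|j|=1$, and $P$ is a power of $v$ times a monomial. Its exponent is the coordinatewise minimum of $a_1$ and $a_2$, which is frozen.
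\end{proof}

\begin{Cor}\label{variables}
Let $v$ be an indeterminate. Every cluster variable $z$ satisfies $z\doteq\Psi(\ch V(\beta))$, where $\beta\in\bbn^{Q_0}$ or $\beta=\alpha_{i'}$ for some $i$.
\end{Cor}

\begin{proof}
Let $q$ be a prime. By Proposition \ref{CC}, Theorem \ref{cusp} and \eqref{letters}, we have
\[
z=v^{c}X^f\,\Psi(\ch V(\beta))\qquad\text{at }v=\sqrt q ,
\]
for some $c,f,\beta$ which might depend on $q$. The exponent $f+\gamma(\beta)$ lies in the finite support of $z$. If $\beta\in\bbn^{Q_0}$, so does $f+\gamma(\beta)+\wB\beta$. Since $\wB$ is injective, the same pair $(f,\beta)$ occurs for infinitely many $q$.

Because $c_0(\ch V(\beta))=1$, it follows that $z=h(v)X^f\Psi(\ch V(\beta))$ for some $h\in\bba$. For infinitely many $q$, the number $h(\sqrt q)$ is an integer power of $\sqrt q$. For large $q$ the exponent must be the degree of $h$, so $h$ is a power of $v$.
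\end{proof}

\section{Main theorem and proof}\label{last}

\subsection{Change of seed}
Fix an additive total order on $\bbz^r$ for which $b_1,\dots,b_n$ are positive. The \emph{lowest coefficient} of a nonzero element of $\mt$ is the coefficient of its smallest exponent. It is multiplicative up to powers of $v$.

\begin{Prop}\label{criterion}
Let $\mb\subset\mup\setminus\{0\}$ satisfy \textup{(B1)} and \textup{(B2)}, and let $t$ be a seed. Suppose that there are $z_1,\dots,z_n\in\mb$ with lowest coefficient $1$ such that $z_i\doteq x_{i;t}$. Then every element of $\mb$ is positive in $t$.
\end{Prop}

\begin{proof}
Let $u\in\mb$. For $a\in\bbn^n$ put $z^a=z_1^{a_1}\cdots z_n^{a_n}$. By (B2) there are decompositions
\begin{equation}\label{decomp}
u\,z^a=\sum_{s=1}^\ell v^{k_s}u_s,\qquad u_s\in\mb .
\end{equation}
We claim that $\ell$ is bounded, independently of $a$ and of the decomposition.

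Set $v=1$ and $f_s=u_s/z^a$. In the variables of the seed $t$, each $f_s$ is a Laurent polynomial with integer coefficients. It takes positive values on $\bbr_{>0}^r$, because $u_s$ and $z^a$ are positive in $t_0$. Since $\sum f_s=u$, we have $0<f_s\le u$ on $\bbr^r_{>0}$.

It follows that the Newton polytope of $f_s$ is contained in that of $u$. Otherwise some linear form $\xi$ would attain its maximum on the first polytope at a single vertex, and this maximum would exceed the maximum on the second. Then $f_s/u$ would be unbounded along the curve $(y^{\xi_1},\dots,y^{\xi_r})$ as $y\to\infty$.

So all $f_s$ lie in the finite-dimensional space of real Laurent polynomials supported in the Newton polytope of $u$. On this space $\|f\|=\int_{[1,2]^r}|f|$ is a norm. There is $\rho>0$ such that $\|f\|\ge\rho$ for all nonzero $f$ with integer coefficients. Since $\sum\|f_s\|=\|u\|$, we get $\ell\le\|u\|/\rho$. This proves the claim.

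Now let $v$ be an indeterminate again, and choose \eqref{decomp} with $\ell$ maximal. Multiply it on the right by $z_i$. The left side becomes a power of $v$ times $uz^{a+\epsilon_i}$. By (B2) and maximality, each $u_sz_i$ must be a single term $v^ku'$ with $u'\in\mb$. Applying the bar involution gives $z_iu_s=v^{-k}u'$. Thus $u_s$ commutes with $z_i$ up to a power of $v$.

By Lemma \ref{adjacent}(3), any two exponents of $u_s$ in the seed $t$ differ by a vector $\wB_te$. The commutation just proved and \eqref{compat} give $d_ie_i=0$ for every $i$. Hence $u_s=h_s(v)X_t^{m_s}$ is a single term. There are therefore $a',a''\in\bbn^n$ with $u_sz^{a'}\doteq h_s(v)z^{a''}$. Comparing lowest coefficients in $t_0$, we see that $h_s$ is a power of $v$ times the lowest coefficient of $u_s$. So $h_s\in\bbn[v^{\pm1}]$ by (B1). Dividing \eqref{decomp} by $z^a$, which is a monomial in the seed $t$, shows that $u$ is positive in $t$.
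\end{proof}

\subsection{The main theorem}

\begin{theorem}\label{main}
Let $(\Lambda,\wB)$ be a compatible pair whose principal part is mutation equivalent to an acyclic skew-symmetrizable matrix. Then the Laurent expansion of every quantum cluster variable in every seed has coefficients in $\bbn[v^{\pm1}]$.

More generally, if $\Psi$ is defined from an acyclic seed, then $\Psi(\ch V)$ is positive in every seed for every $R(\beta)$-module $V$.
\end{theorem}

\begin{proof}
Take an acyclic seed as $t_0$, and let $\mb$ be the set of Corollary \ref{family}. Let $t$ be any seed. By Corollary \ref{variables}, we have $x_{i;t}\doteq z_i$ for elements $z_i=\Psi(\ch V(\beta_i))$ of $\mb$. The lowest coefficient of $z_i$ is $c_0(\ch V(\beta_i))=1$. By Proposition \ref{criterion}, every element of $\mb$ is positive in $t$. Taking composition factors gives the second assertion.

The relation $\doteq$ preserves positivity. So the first assertion follows by applying Corollary \ref{variables} to the given cluster variable.
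\end{proof}

Every finite-dimensional hereditary $\bbf_q$-algebra has an Euler form of the kind considered in \S\ref{hered}. Theorem \ref{cusp} and the first formula in \eqref{flagGr} involve only this form.

\begin{theorem}\label{grass}
Let $M$ be a rigid module over a finite-dimensional hereditary $\bbf_q$-algebra, and let $e$ be a dimension vector. There is a polynomial $P\in\bbn[T]$ with $|\Gr_e(M)|=P(q)$. It depends only on the Euler form, on $e$, and on the classes of the indecomposable summands of $M$.
\end{theorem}

\begin{proof}
Let $M$ be exceptional of class $\beta$. By Theorem \ref{cusp} and \eqref{flagGr}, $|\Gr_e(M)|$ is the value at $v=\sqrt q$ of
\[
v^{\eu{e,\beta-e}}\,c_e(\ch V(\beta))\in\bbn[v^{\pm1}].
\]
The braid group acts transitively on complete exceptional sequences \cite{Rin}, so the set of classes of exceptional modules depends only on the Euler form. Hence this Laurent polynomial takes integer values at the square roots of all primes. It therefore lies in $\bbn[v^2]$.

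If $M\oplus N$ is rigid, Lemma \ref{fibre} gives
\[
|\Gr_e(M\oplus N)|=\sum_{e'+e''=e}q^{\eu{e',N-e''}}\,|\Gr_{e'}(M)|\,|\Gr_{e''}(N)| .
\]
In a nonzero term the exponent equals $\dim\Hom(U,N/W)\ge0$ for suitable $U,W$. The general case follows by induction on the number of summands.
\end{proof}

\begin{remark}
The conjecture remains open here for skew-symmetrizable matrices which are not mutation equivalent to an acyclic one. The proof of Proposition \ref{criterion} does not use acyclicity. What is missing in general is a set $\mb$ satisfying (B1) and (B2) which contains the cluster variables.
\end{remark}

\subsection{An example}
We trace the construction in type $B_2$. Take $r=n=2$ and
\[
\wB=\begin{pmatrix}0&2\\-1&0\end{pmatrix},\qquad\Lambda(\epsilon_1,\epsilon_2)=1,\qquad(d_1,d_2)=(1,2).
\]
The exceptional modules are $S_1,S_2,I_1,P_2$, of classes $\alpha_1,\alpha_2,\alpha_1+\alpha_2,2\alpha_1+\alpha_2$. Writing words in brackets, their flag characters are $[1]$, $[2]$, $[12]$ and $(v+v^{-1})[112]$. Applying $\Psi$ gives
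\begin{gather*}
X_{S_1}=X^{(-1,1)}+X^{(-1,0)},\qquad X_{S_2}=X^{(0,-1)}+X^{(2,-1)},\\
X_{I_1}=X^{(-1,0)}+X^{(-1,-1)}+X^{(1,-1)},\\
X_{P_2}=X^{(-2,1)}+(v+v^{-1})X^{(-2,0)}+X^{(-2,-1)}+X^{(0,-1)} .
\end{gather*}
The Auslander--Reiten sequence ending in $I_1$ is $0\to S_1\to P_2\to I_1\to0$. For $M=I_1$ and $N=S_1$ we have $\lambda=1$, and $Z_g=1$ for $g\ne0$. So \eqref{m3} becomes
\[
X_{S_1}X_{I_1}=vX_{P_2}+1 .
\]
For the quiver Hecke algebra,
\[
[1]*[12]=v\,(v+v^{-1})[112]+[121],\qquad\Psi([121])=1 .
\]
Thus the two terms of the multiplication formula come from the two composition factors of $V(\alpha_1)\circ V(\alpha_1+\alpha_2)$.

\begin{thebibliography}{99}

\bibitem{BR} A. Berenstein and D. Rupel, \emph{Quantum cluster characters of Hall algebras}, Selecta Math. \textbf{21} (2015).

\bibitem{BZ} A. Berenstein and A. Zelevinsky, \emph{Quantum cluster algebras}, Adv. Math. \textbf{195} (2005).

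\bibitem{BMRRT} A. Buan, R. Marsh, M. Reineke, I. Reiten and G. Todorov, \emph{Tilting theory and cluster combinatorics}, Adv. Math. \textbf{204} (2006).

\bibitem{CDZ} X. Chen, M. Ding and H. Zhang, \emph{The cluster multiplication theorem for acyclic quantum cluster algebras}, Int. Math. Res. Not. (2023).

\bibitem{Dav} B. Davison, \emph{Positivity for quantum cluster algebras}, Ann. of Math. \textbf{187} (2018).

\bibitem{DM} B. Davison and T. Mandel, \emph{Strong positivity for quantum theta bases of quantum cluster algebras}, Invent. Math. \textbf{226} (2021).

\bibitem{FZ} S. Fomin and A. Zelevinsky, \emph{Cluster algebras I: Foundations}, J. Amer. Math. Soc. \textbf{15} (2002).

\bibitem{FuZ} C. Fu and H. Zhang, \emph{Acyclic quantum cluster algebras via Hall algebras associated to cluster categories}, arXiv:2609.14388.

\bibitem{Green} J. A. Green, \emph{Hall algebras, hereditary algebras and quantum groups}, Invent. Math. \textbf{120} (1995).

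\bibitem{GHKK} M. Gross, P. Hacking, S. Keel and M. Kontsevich, \emph{Canonical bases for cluster algebras}, J. Amer. Math. Soc. \textbf{31} (2018).

\bibitem{HL} D. Hernandez and B. Leclerc, \emph{Cluster algebras and quantum affine algebras}, Duke Math. J. \textbf{154} (2010).

\bibitem{Huang} M. Huang, \emph{Positivity for quantum cluster algebras from unpunctured orbifolds}, Trans. Amer. Math. Soc. \textbf{376} (2023).

\bibitem{Kac} V. Kac, \emph{Infinite dimensional Lie algebras}, 3rd ed., Cambridge University Press, 1990.

\bibitem{KK} M. Kashiwara and M. Kim, \emph{Laurent phenomenon and simple modules of quiver Hecke algebras}, Compos. Math. \textbf{155} (2019).

\bibitem{KKOP} M. Kashiwara, M. Kim, S.-j. Oh and E. Park, \emph{Laurent family of simple modules over quiver Hecke algebras}, Compos. Math. \textbf{160} (2024).

\bibitem{Kel} B. Keller, \emph{On triangulated orbit categories}, Doc. Math. \textbf{10} (2005).

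\bibitem{KL1} M. Khovanov and A. Lauda, \emph{A diagrammatic approach to categorification of quantum groups I}, Represent. Theory \textbf{13} (2009).

\bibitem{KL2} M. Khovanov and A. Lauda, \emph{A diagrammatic approach to categorification of quantum groups II}, Trans. Amer. Math. Soc. \textbf{363} (2011).

\bibitem{KQ} Y. Kimura and F. Qin, \emph{Graded quiver varieties, quantum cluster algebras and dual canonical basis}, Adv. Math. \textbf{262} (2014).

\bibitem{KR} A. Kleshchev and A. Ram, \emph{Representations of Khovanov--Lauda--Rouquier algebras and combinatorics of Lyndon words}, Math. Ann. \textbf{349} (2011).

\bibitem{LLRZ} K. Lee, L. Li, D. Rupel and A. Zelevinsky, \emph{Greedy bases in rank 2 quantum cluster algebras}, Proc. Natl. Acad. Sci. USA \textbf{111} (2014).

\bibitem{LS} K. Lee and R. Schiffler, \emph{Positivity for cluster algebras}, Ann. of Math. \textbf{182} (2015).

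\bibitem{McN} P. McNamara, \emph{Finite dimensional representations of Khovanov--Lauda--Rouquier algebras I: Finite type}, J. Reine Angew. Math. \textbf{707} (2015).

\bibitem{Qin} F. Qin, \emph{Quantum cluster variables via Serre polynomials}, J. Reine Angew. Math.  \textbf{668} (2012).

\bibitem{Rie} C. Riedtmann, \emph{Lie algebras generated by indecomposables}, J. Algebra \textbf{170} (1994).

\bibitem{Rin} C. M. Ringel, \emph{The braid group action on the set of exceptional sequences of a hereditary Artin algebra}, Contemp. Math. \textbf{171} (1994).

\bibitem{Rou} R. Rouquier, \emph{2-Kac--Moody algebras}, arXiv:0812.5023.

\bibitem{Ru1} D. Rupel, \emph{Proof of the Kontsevich non-commutative cluster positivity conjecture}, C. R. Math. Acad. Sci. Paris \textbf{350} (2012).

\bibitem{Ru2} D. Rupel, \emph{Quantum cluster characters for valued quivers}, Trans. Amer. Math. Soc. \textbf{367} (2015).

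\bibitem{Ru3} D. Rupel, \emph{The Feigin tetrahedron}, SIGMA \textbf{11} (2015).

\bibitem{Sch} A. Schofield, \emph{General representations of quivers}, Proc. London Math. Soc. \textbf{65} (1992).

\bibitem{TW} P. Tingley and B. Webster, \emph{Mirkovi\'c--Vilonen polytopes and Khovanov--Lauda--Rouquier algebras}, Compos. Math. \textbf{152} (2016).

\bibitem{Xu} F. Xu, \emph{On the cluster multiplication theorem for acyclic cluster algebras}, arXiv:0711.3255.

\end{thebibliography}

\end{document}
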